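\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\dual}[2]{\langle#1,#2\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\II}{\mathcal I}
\newcommand{\A}{\mathcal A}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\ba}{\mathbf a}
\newcommand{\bh}{\mathbf h}
\newcommand{\be}{\mathbf e}
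\newcommand{\sco}{\mathfrak s}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ent}{Ent}

\title{Unique ergodicity for hyperbolic equations coupled to a heat bath of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study cubic second order equations on the $d$-dimensional torus in which friction and noise act on only finitely many Fourier modes. All other modes are undamped. The class contains the wave equation for $d=1$ and the beam equation for $d\le2$, and $2d+1$ modes are enough. We prove that the Gibbs measure is the only invariant measure with a finite eighth moment. We also prove that the time-averaged energy of every finite energy solution tends to infinity almost surely. The linear flow does not contract, so we do not use couplings. Instead, we show that the state gains information about the noise no faster than friction contracts phase space volume.
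\end{abstract}

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{main}
u_{tt}+u+(-\Delta)^{\frac s2}u+u^3=-\gamma\Pi u_t+\sqrt{2\gamma}\,\dot B
\end{equation}
on $\T^d=(\R/2\pi\mathbb Z)^d$, with $s\ge2d$ and $\gamma>0$. Here $\Pi$ is the orthogonal projection of $L^2$ onto a space $V$ spanned by finitely many real Fourier modes, and $B$ is a standard Brownian motion in $V$. We write $r=\dim V$ and assume that
\begin{equation}\label{V}
1,\ \cos x_j,\ \sin x_j\in V\qquad(1\le j\le d).
\end{equation}

As a system for $\bu=(u,v)=(u,u_t)$, equation \eqref{main} is the sum of two evolutions.
\begin{enumerate}
\item The Hamiltonian flow of
\[
H(\bu)=\int_{\T^d}\tfrac12v^2+\tfrac12u^2+\tfrac12|(-\Delta)^{\frac s4}u|^2+\tfrac14u^4 .
\]
\item An Ornstein--Uhlenbeck process in the $r$ variables $\Pi v$.
\end{enumerate}
Each of them preserves the Gibbs measure $\rho$, formally given by $e^{-H}\dd u\dd v$. We ask whether the nonlinearity forces the infinitely many modes outside $V$ to take the temperature of the bath, or whether other stationary states exist. One could imagine, for instance, a state in which the high frequencies stay cold. Such a state would be singular with respect to $\rho$, so ergodicity of $\rho$ would not exclude it.

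The invariance of Gibbs measures for Hamiltonian PDEs goes back to \cite{Bou,MV}, among others. When the bath acts on every mode, that is $\Pi=\mathrm{Id}$, uniqueness of the invariant measure was proved by Tolomeo \cite{T1} for $s>d$. Two-dimensional results are in \cite{FT,T2}, and convergence rates in $L^2(\rho)$ are in \cite{BDL}. There is also a large literature on smooth or degenerate noise. See \cite{HM} for the Navier--Stokes equations and \cite{Mar,LW,LL} for wave equations; the last of these treats noise of finite rank. In all these works the damping makes the linear flow exponentially stable. For \eqref{main}, the linear flow is an isometry on a subspace of finite codimension.

Systems in which only a few degrees of freedom touch the bath are well understood in finite dimension, where H\"ormander's theorem applies \cite{EPR}. Rey-Bellet and Thomas \cite{RT} constructed the dynamics and the invariant Gibbs measure for a nonlinear wave equation of this kind. We know of no uniqueness theorem for a nonlinear PDE in which all but finitely many modes are undamped. We prove the following. The phase space $X^\alpha$, which consists of data with $u\in C^\alpha$, is defined in Section \ref{sec:mild}.

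\begin{Theorem}\label{thm1}
Let $s\ge2d$ and $\frac s4-\frac16<\alpha<\frac{s-d}2$, and assume \eqref{V}. Then $\rho$ is invariant for \eqref{main}, and it is the only invariant probability measure $\nu$ on $X^\alpha$ with
\[
\int\norm{\bu}_{X^\alpha}^8\dd\nu<\infty .
\]
In particular $\rho$ is ergodic. Moreover, let $\bu_t$ be the solution with any initial datum in $X^\alpha$. Almost surely on the event
$\{\limsup_{T\to\infty}\frac1T\int_0^T\norm{\bu_t}_{X^\alpha}^8\dd t<\infty\}$, we have
\begin{equation}\label{birkhoff}
\lim_{T\to\infty}\frac1T\int_0^TF(\bu_t)\dd t=\int F\dd\rho
\end{equation}
for every bounded continuous $F$ on $L^2\times H^{-\frac s2}$.
\end{Theorem}

Since $\rho$ has infinite energy, one expects the bath to heat a finite energy solution without limit. This is the ultraviolet catastrophe of classical field theory. The next result confirms it, with no assumption on the solution.

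\begin{Theorem}\label{thm2}
Let $s\ge2d$ and assume \eqref{V}. Then \eqref{main} has no invariant probability measure with $\int H\dd\nu<\infty$. For every initial datum in $H^{\frac s2}\times L^2$,
\[
\lim_{T\to\infty}\frac1T\int_0^TH(\bu_t)\dd t=+\infty\qquad\text{almost surely.}
\]
\end{Theorem}

Both theorems fail if $u^3$ is removed, or if $\gamma=0$. They also fail if $V$ contains only the constants, because then the spatially constant solutions carry an invariant measure. Every Galerkin truncation of \eqref{main} has an invariant measure of finite mean energy, so Theorem \ref{thm2} is an infinite-dimensional effect.

We do not prove that the event in Theorem \ref{thm1} has full probability for every initial datum, and we do not treat $d<s<2d$.

\subsection{Plan of the proof and of the paper}

Let $\bu_t$ be a stationary solution, and let $I_t$ be the mutual information between $\bu_t$ and the noise on $[0,t]$. Suppose first that the system is finite-dimensional and that the invariant measure has a smooth density. For a fixed noise, the flow contracts volume at rate $\gamma r$, and therefore $I_t=\gamma rt$. On the other hand, $I_t$ equals $\gamma t$ times the Fisher information in the variables $\Pi v$; see \cite{Bax,BBP} for identities of this type. The energy balance gives $\E\norm{\Pi v}^2=r$. So equality holds in the Cram\'er--Rao inequality, and $\Pi v$ is Gaussian and independent of the other variables.

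In infinite dimension there is no volume, and an invariant measure has no known regularity. The main work is to prove $I_t\le\gamma rt$ nevertheless.
\begin{itemize}
\item Section 2 constructs the flow. It also shows that the flow almost preserves distances at high frequency.
\item Section 3 observes the solution with a Gaussian error of size $\delta$. The information in such an observation depends only on distances, and this gives $I_t<\infty$.
\item Section 4 deduces from $I_t<\infty$ and a control argument that the gradient is closable for the invariant measure. This weak regularity makes the contribution of the nonlinearity vanish as $\delta\to0$, and gives $I_t\le\gamma rt$. We then propagate the Gibbs property from $\Pi v$ to all modes.
\end{itemize}

Several ingredients come from elsewhere. Entropy production is used to classify stationary states in \cite{FFL}. Lemma \ref{gauss} is a form of the identity of Guo, Shamai and Verd\'u \cite{GSV}, and it plays the role of the DiPerna--Lions commutator \cite{DL}. Proposition \ref{closable} concerns the tangent bundle of a measure in the sense of \cite{BBS}. The use of large controls follows \cite{AS,GHM}. The final identification of $\rho$ is close in spirit to \cite{AmS}.

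\subsection{Mild formulation}\label{sec:mild}

Put $\sigma=\frac s2\ge d$ and $\Lambda=(1+(-\Delta)^\sigma)^{1/2}$. Let $\A(u,v)=(v,-\Lambda^2u)$ and $S(t)=e^{t\A}$. The group $S(t)$ is unitary on $\HH^\beta=H^\beta\times H^{\beta-\sigma}$, with the norm
\[
\norm{\bu}_\beta^2=\norm{\Lambda^{\beta/\sigma}u}_{L^2}^2+\norm{\Lambda^{\beta/\sigma-1}v}_{L^2}^2 .
\]
The energy space is $\EE=\HH^\sigma$. Write $C^\beta=B^\beta_{\infty,\infty}$. Adapting \cite{T1} to the undamped propagator, let $X=X^\alpha$ be the completion of the trigonometric polynomials under
\[
\norm{\bu}_X=\sup_{t\in\R}e^{-|t|}\norm{S(t)\bu}_{C^\alpha\times C^{\alpha-\sigma}} .
\]
Then $S(t)$ is a strongly continuous group on $X$, and $X\subset\HH^\beta$ for $\beta<\alpha$. By Bernstein's inequality, the embeddings $\EE\subset X$ and $X^\alpha\subset X^{\alpha'}$, $\alpha'<\alpha$, are compact.

Let $N(\bu)=(0,-u^3-\gamma\Pi v)$. A solution of \eqref{main} is a continuous $X$-valued path with
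\begin{equation}\label{mild}
\bu_t=S(t)\bu_0+\sqrt{2\gamma}\int_0^tS(t-t')(0,\mathrm dB_{t'})+\int_0^tS(t-t')N(\bu_{t'})\dd t' .
\end{equation}
After an integration by parts, the first integral makes sense for every continuous $V$-valued path $B$ with $B_0=0$.

Let $\mu$ be the centred Gaussian measure under which $u$ and $v$ are independent, with covariances $\Lambda^{-2}$ and $\mathrm{Id}$ on $L^2$. We define $\mathrm d\rho=Z^{-1}\exp(-\frac14\int u^4)\dd\mu$.

\subsection{Notation}

Implicit constants may depend on $d,s,\alpha,\gamma,V$. We have $\alpha>\frac\sigma2-\frac16\ge\max(\frac13,\frac\sigma3,\frac d4)$. We fix
\[
\eps=10^{-3},\qquad a=\tfrac\sigma2-\tfrac16,\qquad\kappa=\tfrac16+\eps ,
\]
and write $\HH=\HH^a$, $|\cdot|=\norm\cdot_a$ and $\norm\cdot_-=\norm\cdot_{-\kappa}$. Then $X\subset\HH$. Since $a+\kappa>\frac d2$, the embedding $\HH\subset\HH^{-\kappa}$ is Hilbert--Schmidt. Hence a white noise $G$ on $\HH$ takes values in $\HH^{-\kappa}$, and $\norm G_-$ has all moments. Brackets without a subscript denote the $L^2$ pairing.

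We put $P_M=\chi(D/M)$, where $\chi$ is smooth, radial and non-increasing, $\chi(\xi)=1$ for $|\xi|\le1$, and $\chi(\xi)=0$ for $|\xi|\ge2$. We also put $P_0=0$ and $P_M^\perp=(1-P_M^2)^{1/2}$.

A function is \emph{cylindrical} if it is a smooth function of finitely many Fourier coefficients, bounded together with its derivatives. We write $I(\cdot\,;\cdot)$ for mutual information and $\Ent$ for Shannon entropy. We use the chain rule for $I$, its lower semicontinuity under convergence in law, and the Donsker--Varadhan inequality.

\section{Well posedness and invariance}

\subsection{The flow}

\begin{Proposition}\label{flow}
For every $\bu_0\in X$ and every continuous $B$, equation \eqref{mild} has a unique global solution $\Phi_t^B(\bu_0)$. It depends continuously on $(t,B,\bu_0)$, and it stays in $\EE$ if $\bu_0\in\EE$. The map $\Phi^B_t$ is a $C^1$ diffeomorphism of $X$. Both it and its inverse map bounded sets to bounded sets. The derivative $J_t=D\Phi_t^B(\bu_0)$ restricts to an isomorphism of $\EE$, which depends continuously on $(B,\bu_0)$, and
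\begin{equation}\label{Jbound}
\norm{J_t^{\pm1}-S(\pm t)}_{\EE\to\EE}\le\exp\Big(C\int_0^t(1+\norm{u}_{L^\infty}^2)\dd t'\Big)-1 .
\end{equation}
The same holds for $\gamma=0$, in which case we denote the flow by $\Psi_t$.
\end{Proposition}

\begin{proof}
The map $N:X\to\EE$ is a continuous polynomial. So the contraction principle gives local solutions, forward and backward in time, which depend smoothly on the data.

Let $\mathbf z$ be the sum of the first two terms in \eqref{mild}, and let $\bw=\bu-\mathbf z\in C_t\EE$. We have
\[
\norm{(z+w)^3-w^3}_{L^2}\les(1+\norm z_{L^\infty})^3(1+\norm w_{L^4}^2).
\]
As in \cite{BT}, this gives $|\frac{\mathrm d}{\mathrm dt}H(\bw)|\les(1+\norm{\mathbf z}_X)^3(1+H(\bw))$. So solutions are global in both time directions, with bounds that are uniform on bounded sets. The remaining claims follow from Gronwall's lemma for the linearised equation, since $\norm{DN(\bu)}_{\EE\to\EE}\les1+\norm u_{L^\infty}^2$.
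\end{proof}

In particular \eqref{main} defines a Feller process on $X$.

\begin{Proposition}\label{invariance}
The measure $\rho$ is invariant, and $\norm\bu_X$ has all moments under $\rho$.
\end{Proposition}

\begin{proof}
We follow \cite[Sections 2 and 4]{T1}. By Kolmogorov's criterion, the supremum over $t\in[0,1]$ of $\norm{S(t)\bu}_{C^\beta\times C^{\beta-\sigma}}$ has all moments under $\mu$ when $\beta<\sigma-\frac d2$. Since $S(t)$ preserves $\mu$, we may sum over unit time intervals. This gives $\mu(X)=1$ and the moment bounds.

Replace $u^3$ by $P_M(P_Mu)^3$, with $M$ large. The modes above $2M$ then evolve by $S(t)$, and the others solve a finite-dimensional Langevin equation. So the probability measure proportional to $\exp(-\frac14\int(P_Mu)^4)\mu$ is invariant for the truncated equation. As $M\to\infty$, these measures converge to $\rho$ in total variation. The truncated flows converge pointwise in $X$ by Gronwall's lemma.
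\end{proof}

The next lemma shows how a large shift in one direction produces a shift in a new direction.

\begin{Lemma}\label{fast}
Let $\gamma\ge0$, $B=0$, $\bu\in X$, and let $e$ be a trigonometric polynomial. Consider one of the two choices
\begin{enumerate}[\rm(a)]
\item $\ba=(0,\lambda e)$, $\tau=\lambda^{-1}$, $\bh=(e,-\gamma\Pi e)$;
\item $\ba=(\lambda e,0)$, $\tau=\lambda^{-3}$, $\bh=(0,-e^3)$.
\end{enumerate}
Let $\bw_t=\Phi_t^0(\bu+\ba)-\ba$. As $\lambda\to+\infty$, we have $\bw_{\theta\tau}\to\bu+\theta\bh$ in $X$, uniformly for $\theta\in[0,1]$. Moreover $\norm{J_\tau(\bu+\ba)^{-1}-S(-\tau)}_{\EE\to\EE}\to0$.
\end{Lemma}

\begin{proof}
We have
\[
\bw_t=S(t)\bu+\int_0^tS(t-t')\big(\A\ba+N(\bw_{t'}+\ba)\big)\dd t' .
\]
In both cases $\tau(\A\ba+N(\bw+\ba))\to\bh$ in $\EE$, uniformly for $\bw$ in bounded subsets of $X$. A continuity argument shows that $\bw$ stays bounded on $[0,\tau]$, and the first claim follows. The integral in \eqref{Jbound} is $O(\lambda^{-1})$, which gives the second.
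\end{proof}

\subsection{Differences of solutions}

Define the \emph{size} of a solution to be
\[
1+\sup_{0\le t\le1}\big(\norm{u_t}_{C^{1/5}}+\norm{\bu_t}_X^{1/2}\big).
\]
From now on, a subscript $t$ denotes evaluation at time $t$. We call an interval $[t_0,t_1]\subset[0,1]$ \emph{$R$-short} if $t_1-t_0\le cR^{-2}$, where $c>0$ is a small constant fixed in the next proof.

\begin{Lemma}\label{diff}
Let $\bu,\bu'$ be solutions of size at most $R$ with the same $B$, and let $\Delta=\bu-\bu'$. Let $[t_0,t_1]$ be $R$-short and $t,\tau\in[t_0,t_1]$. Then
\begin{equation}\label{duh}
\norm{\Delta_t-S(t-\tau)\Delta_\tau}_{\sigma-\kappa}\le\tfrac14\norm{\Delta_\tau}_- ,
\end{equation}
and the same bound holds for solutions of the equation linearised along $\bu$. Moreover, for dyadic $K\ge1$,
\begin{align}
\big||\Delta_{t_1}|^2-|\Delta_{t_0}|^2\big|&\les R^{\frac12}\norm{\Delta_\tau}_-^2,\label{all}\\
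\big||P_K^\perp\Delta_{t_1}|^2-|P_K^\perp\Delta_{t_0}|^2\big|&\les R^4K^{-\frac1{20}}\norm{\Delta_\tau}_-^2 .\label{high}
\end{align}
\end{Lemma}

\begin{proof}
Write $\Delta=(w,\dot w)$ and $Q=u^2+uu'+u'^2$. Then
\begin{equation}\label{weq}
\ddot w+\Lambda^2w+Qw+\gamma\Pi\dot w=0,\qquad\norm Q_{C^{1/5}}\les R^2 .
\end{equation}
Since $\kappa<\frac15$, multiplication by a $C^{1/5}$ function is bounded on $H^{-\kappa}$. Hence
\[
\norm{(0,Qw+\gamma\Pi\dot w)}_{\sigma-\kappa}\les R^2\norm\Delta_- .
\]
For small $c$, Duhamel's formula gives \eqref{duh} and $\norm{\Delta_t}_-\le2\norm{\Delta_\tau}_-$. The linearised equation is \eqref{weq} with $Q=3u^2$.

Normalise $\norm{\Delta_\tau}_-=1$. Let $m_1=P_1^2$, and let $m_M=P_M^2-P_{M/2}^2$ for dyadic $M\ge2$. Let $T=m_M\Lambda^{2a/\sigma-2}$, a multiplier of size $M^{-\sigma-1/3}$. Then
\[
D_M:=\dual{m_M\Delta_t}{\Delta_t}_\HH\Big|_{t=t_0}^{t=t_1}=-2\int_{t_0}^{t_1}\dual{T(Qw+\gamma\Pi\dot w)}{\dot w}\dd t .
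\]
We claim that
\begin{equation}\label{DM}
|D_M|\les\min\big(M^{2\eps},R^4M^{-\frac1{20}}\big).
\end{equation}
Summing over all $M$, with a split at $M=R^{80}$, then gives \eqref{all}. Summing over $M>K$ gives \eqref{high}.

At frequency $M$, the $L^2$ norms of $w$, $Qw$ and $\dot w$ are bounded by constants times $M^\kappa$, $R^2M^\kappa$ and $M^{\sigma+\kappa}$. Since $2\kappa-\frac13=2\eps$ and $R^2(t_1-t_0)\le c$, we obtain $|D_M|\les M^{2\eps}$.

For the second bound we may assume that $M\ge256$ and $m_M\Pi=0$. Define $\tilde Q$ like $Q$, with $u,u'$ replaced by $P_{\sqrt M}u,P_{\sqrt M}u'$. Since $\norm\bu_X,\norm{\bu'}_X\le R^2$ and $\alpha>\frac13$,
\[
\norm{Q-\tilde Q}_{C^{1/5}}\les R^4M^{-\frac1{15}},\quad
\norm{\partial_t\tilde Q}_{L^\infty}\les R^4M^{\frac\sigma2},\quad
\norm{\nabla\tilde Q}_{L^\infty}\les R^4M^{\frac12}.
\]
So $Q-\tilde Q$ contributes $O(R^4M^{2\eps-1/15})$ to $D_M$. Let $y$ be the projection of $w$ to the frequencies $M/4\le|n|\le4M$. Then
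\[
\dual{T\tilde Qw}{\dot w}=\dual{T\tilde Qy}{\dot y}
=\tfrac12\partial_t\dual{T\tilde Qy}y-\tfrac12\dual{T(\partial_t\tilde Q)y}y+\tfrac12\dual{[T,\tilde Q]y}{\dot y}.
\]
The kernel of $T$ gives $\norm{[T,\tilde Q]}_{L^2\to L^2}\les M^{-\sigma-4/3}\norm{\nabla\tilde Q}_{L^\infty}$. The time integrals of the three terms are therefore $O(R^4M^{2\eps-\sigma})$, $O(R^4M^{2\eps-\sigma/2})$ and $O(R^4M^{2\eps-1/2})$. This proves \eqref{DM}.
\end{proof}

\subsection{Stationary solutions}

Until Section \ref{sec:end}, $\nu$ is an invariant probability measure on $X$ which satisfies one of the conditions
\begin{equation}\label{AB}
\text{(A)}\quad\int\norm\bu_X^8\dd\nu<\infty,\qquad\qquad\text{(B)}\quad\int H\dd\nu<\infty .
\end{equation}
We let $\bu_0$ have law $\nu$ and be independent of $B$. We denote by $\mathsf R$ the smallest power of $2$ which bounds the size of the solution.

\begin{Lemma}\label{moments}
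The variables $\mathsf R^{5/2}$, $|\bu_0|^2$, $\norm{u_0}_{L^4}^4$ and $\norm{u_0}_{L^6}^3$ are integrable, and
\begin{equation}\label{balance}
\int\norm{\Pi v}_{L^2}^2\dd\nu=r .
\end{equation}
\end{Lemma}

\begin{proof}
Assume (A). By \eqref{mild} and stationarity, $\sup_{t\le1}\norm{\bu_t}_X$ has a moment of order $\frac83$. This gives the integrability statements.

For large $M$, It\^o's formula for $H(P_M\bu_t)$ and stationarity give
\[
\gamma\int(r-\norm{\Pi v}_{L^2}^2)\dd\nu=\int\dual{P_Mv}{P_M(u^3)-(P_Mu)^3}\dd\nu .
\]
We estimate the right side as in \cite{CET}. Put $l=P_{M/8}u$. Then $P_Ml=l$, $P_M(l^3)=l^3$ and $\norm{u-l}_{L^\infty}\les M^{-\alpha}\norm\bu_X$. So, in $L^\infty$,
\[
P_M(u^3)-(P_Mu)^3=3[P_M,l^2](u-l)+O(M^{-2\alpha}\norm\bu_X^3)=O(M^{-\alpha-\frac13}\norm\bu_X^3).
\]
Also $\norm{P_Mv}_{L^\infty}\les M^{\sigma-\alpha}\norm\bu_X$. Since $\sigma-2\alpha-\frac13<0$, letting $M\to\infty$ gives \eqref{balance}.

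Assume (B). It\^o's formula reads
\[
\mathrm dH=\gamma(r-\norm{\Pi v}_{L^2}^2)\dd t+\sqrt{2\gamma}\dual v{\mathrm dB}.
\]
It gives \eqref{balance} and $\E\sup_{t\le1}H(\bu_t)<\infty$. By Bernstein's inequality, the part of $u$ at frequency $M$ has $L^\infty$ norm
\[
\les\big(M^{\frac d4}\norm u_{L^4}\big)^{\frac25}\big(M^{-\frac d2}\norm u_{H^\sigma}\big)^{\frac35}\les M^{-\frac15}H^{\frac25}.
\]
Thus $\norm u_{C^{1/5}}\les H^{2/5}$. Also $\norm\bu_X^2\les H$ and $\norm u_{L^6}^3\le\norm u_{L^\infty}\norm u_{L^4}^2\les H^{9/10}$. The integrability statements follow.
\end{proof}

\section{Information estimates}

\subsection{Observations with Gaussian error}

Let $x$ be a random variable with law $m$, and let $Z(x)$ take values in a separable Hilbert space. Let $G$ be an independent white noise on that space. For $\delta>0$ put
\[
Y=Z(x)+\delta G,\qquad\II_\delta(Z)=I(x;Y).
\]
The quantity $\II_\delta(Z)$ is unchanged by translations and isometric embeddings of $Z$, and $\II_\delta(Z)\le\E|Z|^2/(2\delta^2)$.

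A \emph{replica} $(x',G')$ is a copy of $(x,G)$ which is conditionally independent of it given $Y$, and has the same conditional law. In particular $(x',G')$ and $(x,G)$ have the same law, and
\begin{equation}\label{replica}
Z(x)-Z(x')=\delta(G'-G).
\end{equation}

\begin{Lemma}\label{gauss}
Let $Z_\tau(x)$ be $C^1$ in $\tau$, with $Z$ and $\partial_\tau Z$ uniformly bounded. Then
\[
\frac{\mathrm d}{\mathrm d\tau}\II_\delta(Z_\tau)=\frac1{4\delta^2}\,\E\big[\partial_\tau|Z_\tau(x)-Z_\tau(x')|^2\big].
\]
Here $x'$ is the replica for the observation at parameter $\tau$, and the derivative on the right is taken with $x,x'$ fixed.
\end{Lemma}

\begin{proof}
Write $Z=Z_\tau(x)$ and $Z'=Z_\tau(x')$, and use a dot for $\partial_\tau$. In this proof, brackets denote the inner product of the Hilbert space. By the Cameron--Martin formula, the conditional law of $x'$ given $(x,G)$ is proportional to $e^Um(\mathrm dx')$, where
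\[
U=\delta^{-1}\dual G{Z'-Z}-\tfrac12\delta^{-2}|Z'-Z|^2,
\qquad\text{and}\qquad\II_\delta=-\E\log\int e^U\dd m .
\]
Hence $\dot\II_\delta=-\delta^{-1}\E\dual G{\dot Z'-\dot Z}+\delta^{-2}\E\dual{Z'-Z}{\dot Z'-\dot Z}$. Let $x''$ be a second replica. Gaussian integration by parts gives
\[
\E\dual G{\dot Z'-\dot Z}=\delta^{-1}\E\dual{Z'-Z''}{\dot Z'-\dot Z}.
\]
So $\dot\II_\delta=\delta^{-2}\E\dual{Z''-Z}{\dot Z'-\dot Z}$. The variables $x,x',x''$ are exchangeable, so this equals $\frac12\delta^{-2}\E\dual{Z-Z'}{\dot Z-\dot Z'}$.
\end{proof}

\subsection{Information along the flow}\label{sec:along}

In this subsection the path $B$ is fixed. The datum $x=\bu_0$ has a law $m$, concentrated on data whose solutions have size at most $R$. We compare $\II_\delta(\bu_{t_0})$ and $\II_\delta(\bu_{t_1})$, computed in $\HH$, for an $R$-short interval $[t_0,t_1]$.

Let $K$ be $0$ or dyadic. For $\tau\in[t_0,t_1]$ put $\theta=(\tau-t_0)/(t_1-t_0)$ and
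\begin{equation}\label{Z}
Z_\tau=\big(P_K\bu_\tau,\ \sqrt{1-\theta}\,P_K^\perp\bu_{t_0},\ \sqrt\theta\,P_K^\perp\bu_{t_1}\big)\in\HH^3 .
\end{equation}
So the low frequencies follow the flow, and the high frequencies are interpolated between the two ends. For $i=0,1$ we have $\II_\delta(Z_{t_i})=\II_\delta(\bu_{t_i})$.

After subtracting the deterministic term $P_K(0,\sqrt{2\gamma}B_\tau)$, the curve $Z_\tau$ is uniformly continuous on $[t_0,t_1]$ and satisfies the hypotheses of Lemma \ref{gauss} on compact subsets of $(t_0,t_1)$. Let $\bu'$ be the solution issued from the replica, and let $\Delta=\bu-\bu'$. Then
\begin{equation}\label{dI}
\frac{\mathrm d}{\mathrm d\tau}\II_\delta(Z_\tau)=\frac1{4\delta^2}\,\E\Big[\partial_\tau|P_K\Delta_\tau|^2+\frac{|P_K^\perp\Delta_{t_1}|^2-|P_K^\perp\Delta_{t_0}|^2}{t_1-t_0}\Big].
\end{equation}

Write $G=(G_1,G_2,G_3)$ and set
\[
g=P_KG_1+\sqrt{1-\theta}\,P_K^\perp S(\tau-t_0)G_2+\sqrt\theta\,P_K^\perp S(\tau-t_1)G_3 .
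\]
This is a white noise on $\HH$, independent of $\bu$. Define $g'$ from $G'$ in the same way. Apply the linear map $G\mapsto g$ to \eqref{replica} and use \eqref{duh}. We obtain
\begin{equation}\label{Delta}
\Delta_\tau=\delta(g'-g)+(P_K^\perp)^2\mathbf r,\qquad\norm{\mathbf r}_{\sigma-\kappa}\le\tfrac14\norm{\Delta_\tau}_- .
\end{equation}
In particular,
\begin{equation}\label{Deltabound}
\norm{\Delta_\tau}_-\le\tfrac43\delta\norm{g'-g}_- .
\end{equation}

\begin{Lemma}\label{crude}
We have $|\II_\delta(\bu_0)-\II_\delta(\bu_1)|\les R^{5/2}$, uniformly in $\delta$, $B$ and $m$.
\end{Lemma}

\begin{proof}
Take $K=0$. By \eqref{dI}, \eqref{all} and \eqref{Deltabound}, the change of $\II_\delta$ over an $R$-short interval is $O(R^{1/2})$. The interval $[0,1]$ is a union of $O(R^2)$ such intervals.
\end{proof}

\subsection{Information carried by the noise}

We return to the stationary solution, and put $I_t=I(B|_{[0,t]};\bu_t)$. Let $\mathcal D_\delta(B,\mathsf R)$ be the value of $\II_\delta(\bu_0)-\II_\delta(\bu_1)$ when $m$ is the conditional law of $\bu_0$ given $(B,\mathsf R)$.

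\begin{Proposition}\label{info}
We have $I_t=tI_1$ for rational $t>0$, and
\begin{equation}\label{I1}
I_1\le\E\Big[\limsup_{k\to\infty}\mathcal D_{1/k}(B,\mathsf R)\Big]<\infty .
\end{equation}
\end{Proposition}

\begin{proof}
Let $B^1$ and $B^2$ be the increments of $B$ on $[0,t]$ and on $[t,t+t']$. Then
\[
I_{t+t'}=I(B^2;\bu_{t+t'})+I(B^1;\bu_{t+t'}\mid B^2).
\]
The first term is $I_{t'}$ by stationarity. The second is $I_t$, because $B^2$ is independent of $(B^1,\bu_t)$ and the flow is invertible. So $I_t$ is additive.

Now let $B$ denote the path on $[0,1]$, and put $Y_i=\bu_i+\delta G$ for $i=0,1$. By independence, stationarity and the chain rule,
\[
I(\bu_0;Y_0\mid B)=I(\bu_0;Y_0)=I(\bu_1;Y_1)=I(B;Y_1)+I(\bu_1;Y_1\mid B).
\]
These quantities are finite because $\E|\bu_0|^2<\infty$. For both values of $i$, the variable $\mathsf R$ is a function of $(\bu_i,B)$. Hence
\[
I(\bu_i;Y_i\mid B)=I(\mathsf R;Y_i\mid B)+I(\bu_i;Y_i\mid B,\mathsf R).
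\]
Since $\mathsf R$ is dyadic and integrable, $\Ent(\mathsf R\mid B)<\infty$. We have $I(\mathsf R;Y_i\mid B)\le\Ent(\mathsf R\mid B)$. By lower semicontinuity, the left side converges to the right side as $\delta\to0$. Subtracting the identities for $i=0$ and $i=1$ gives
\[
I(B;Y_1)=\E\,\mathcal D_\delta(B,\mathsf R)+o(1).
\]
Finally $I_1\le\liminf_{\delta\to0}I(B;Y_1)$. By Lemmas \ref{crude} and \ref{moments}, $|\mathcal D_\delta|$ is dominated by the integrable variable $C\mathsf R^{5/2}$. Fatou's lemma gives \eqref{I1}.
\end{proof}

Below, $\Div$ is the divergence in the variables $\Pi v$, and $V$ carries the $L^2$ norm.

\begin{Corollary}\label{score}
\begin{enumerate}[\rm(i)]
\item For every rational $t>0$ and almost every $B$, we have $(\Phi_t^B)_\sharp\nu\ll\nu$.
\item There is $\sco\in L^2(\nu;V)$ with $\int\norm\sco^2\dd\nu\le I_1/\gamma$ and
\begin{equation}\label{ibp}
\int\Div f\dd\nu=\int\dual\sco f\dd\nu\qquad\text{for all cylindrical }f:X\to V .
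\end{equation}
\item The conditional law of $\Pi v$ given the other Fourier coefficients is almost surely absolutely continuous.
\end{enumerate}
\end{Corollary}

\begin{proof}
Since $I_t<\infty$, the law of $(B,\bu_t)$ is absolutely continuous with respect to the product of its marginals. This gives (i).

Under the product law, the exponential of $\sqrt{2\gamma}\dual{f(\bu_t)}{B_t}-\gamma t\norm{f(\bu_t)}^2$ has mean $1$. By the Donsker--Varadhan inequality,
\[
\sqrt{2\gamma}\,\E\dual{f(\bu_t)}{B_t}-\gamma t\int\norm f^2\dd\nu\le tI_1
\]
for rational $t$. By Lemma \ref{moments}, the drift of $f(\bu_t)$ is bounded in $L^{4/3}$ of the probability space. So It\^o's formula gives
\[
\E\dual{f(\bu_t)}{B_t}=\sqrt{2\gamma}\,t\int\Div f\dd\nu+O(t^{\frac32}).
\]
Letting $t\to0$, we find $\int(2\Div f-\norm f^2)\dd\nu\le I_1/\gamma$. After optimising over multiples of $f$, the Riesz representation theorem gives (ii).

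Now test \eqref{ibp} with products of a function of $\Pi v$ and a function of the other coefficients. We find that almost every conditional law $\varpi$ satisfies $\nabla\varpi=-\sco\varpi$ in the sense of distributions on $V$. A measure whose gradient is a finite measure is absolutely continuous, which gives (iii).
\end{proof}

\section{Ergodicity}

\subsection{Closability of the gradient}

For $h\in C^1(X)$, let $\nabla h(\bu)\in\EE^*$ be the restriction of $Dh(\bu)$ to $\EE$. Call a sequence $h_k\in C^1(X)$ \emph{null} if $h_k\to0$ uniformly and $\sup_k\norm{\nabla h_k}_{\EE^*}$ is bounded on bounded subsets of $X$.

\begin{Proposition}\label{closable}
For every null sequence $h_k$ and every $\xi\in L^1(\nu;\EE)$ with bounded support in $X$,
\[
\int\nabla h_k(\bu)[\xi(\bu)]\dd\nu(\bu)\longrightarrow0 .
\]
\end{Proposition}

The proof uses the following deterministic fact.

\begin{Lemma}\label{control}
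Let $\bu\in X$ and $\zeta\in\EE^*$. Suppose that $\zeta[J_t^{-1}(0,1)]=0$ for all $t\ge0$ and all continuous $B$, where $J_t=D\Phi_t^B(\bu)$. Then $\zeta=0$.
\end{Lemma}

\begin{proof}
Let $\ZZ$ be the closure in $X\times\EE^*$ of the set of all pairs $(\Phi_t^B(\bu),\zeta\circ J_t^{-1})$. By concatenation and continuity, $\ZZ$ is mapped into itself by every lifted flow
\[
(\bw,\eta)\mapsto\big(\Phi_t^B(\bw),\ \eta\circ D\Phi_t^B(\bw)^{-1}\big).
\]

Let $\mathfrak h$ be the set of $\bh$ such that $(\bw,\eta)\mapsto(\bw+\lambda\bh,\eta)$ maps $\ZZ$ into itself for every $\lambda\in\R$. This is a linear space. It contains $(0,e)$ for $e\in V$, as one sees by taking $\sqrt{2\gamma}B_t=te/\tau$ on $[0,\tau]$ and letting $\tau\to0$.

Let $e$ be a trigonometric polynomial. By Lemma \ref{fast}(a), $(0,e)\in\mathfrak h$ implies $(e,0)\in\mathfrak h$. By Lemma \ref{fast}(b), $(e,0)\in\mathfrak h$ implies $(0,e^3)\in\mathfrak h$. So the trigonometric polynomials $e$ with $(0,e)\in\mathfrak h$ form a linear space which contains $V$ and is closed under cubes. By polarisation it is closed under triple products. By \eqref{V} it contains every trigonometric polynomial. Hence $\mathfrak h$ contains all pairs of trigonometric polynomials.

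Write a covector as $\eta[(y_1,y_2)]=\dual p{y_1}+\dual q{y_2}$, with $p\in H^{-\sigma}$ and $q\in L^2$. Along the lifted flow, with first component of the solution denoted by $w$,
\[
\dot p=(\Lambda^2+3w^2)q,\qquad\dot q=-p+\gamma\Pi q .
\]
By assumption $\int q=0$ on $\ZZ$. Differentiating once in time gives $\int p=0$ on $\ZZ$. Differentiating again gives $\int w^2q=0$ on $\ZZ$. We may replace $w$ by $w+\lambda e$, so $\int e^2q=0$ for every trigonometric polynomial $e$. Thus $q=0$ on $\ZZ$, and then $p=0$ by the equation for $q$. Since $(\bu,\zeta)\in\ZZ$, we conclude that $\zeta=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{closable}]
First let $\xi=\psi\cdot(0,1)$, where $\psi\in L^1(\nu)$ has bounded support. Disintegrate $\nu$ along the fibres parallel to $\{0\}\times V$. On each fibre, the derivative of $h_k$ in the direction $(0,1)$ is locally bounded and tends to $0$ in distributions. So it tends to $0$ weakly-$*$ in $L^\infty_{\mathrm{loc}}$. Corollary \ref{score}(iii) and dominated convergence prove the claim for such $\xi$.

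In general, pass to a subsequence along which $\nabla h_k$ converges weakly-$*$ in $L^\infty(\nu;\EE^*)$ on every ball of $X$. Call the limit $\zeta$. It suffices to show that $\zeta=0$ almost everywhere.

Fix a rational $t$ and a path $B$ for which $\Phi=\Phi_t^B$ satisfies $\Phi_\sharp\nu\ll\nu$. By Proposition \ref{flow}, the sequence $h_k\circ\Phi^{-1}$ is null. For bounded $\psi$ with bounded support,
\[
\int\psi\,\nabla h_k[J_t^{-1}(0,1)]\dd\nu
=\int(\psi\circ\Phi^{-1})\frac{\mathrm d\Phi_\sharp\nu}{\mathrm d\nu}\,\nabla(h_k\circ\Phi^{-1})[(0,1)]\dd\nu .
\]
The right side tends to $0$ by the first paragraph. So $\zeta[J_t^{-1}(0,1)]=0$ almost everywhere.

By Corollary \ref{score}(i) and Fubini's theorem, for $\nu$-almost every $\bu$ this identity holds for all rational $t$ and almost every $B$. Wiener measure has full support, so by continuity it holds for all $t$ and $B$. Lemma \ref{control} gives $\zeta(\bu)=0$.
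\end{proof}

\subsection{The sharp information bound}

\begin{Proposition}\label{sharp}
We have $I_1\le\gamma r$.
\end{Proposition}

\begin{proof}
Fix $B$ and a value $R$ of $\mathsf R$ with positive conditional probability. Let $m$ be the conditional law of $\bu_0$. It has bounded support and a bounded density with respect to $\nu$. By \eqref{I1}, it suffices to prove that, for every $R$-short interval and along $\delta=1/k$,
\begin{equation}\label{goal}
\liminf_{\delta\to0}\big(\II_\delta(\bu_{t_1})-\II_\delta(\bu_{t_0})\big)\ge-\gamma r(t_1-t_0).
\end{equation}

We use the notation of Section \ref{sec:along}, with $K$ so large that $P_K\Pi=\Pi$. Constants may now depend on $R$ and $t_1-t_0$, but not on $K$, $\tau$ or $\delta$. Fix $\tau\in(t_0,t_1)$. Functions without a time index are evaluated at time $\tau$.

For $\xi=(\xi_1,\xi_2)$ and $\eta$ in $\HH^{-\kappa}$, define
\[
\QQ_Q(\xi,\eta)=\dual{(0,Q\xi_1)}{P_K^2\eta}_\HH .
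\]
As in the proof of Lemma \ref{diff},
\begin{equation}\label{Qbound}
|\QQ_Q(\xi,\eta)|\les K^{2\eps}\norm Q_{C^{1/5}}\norm\xi_-\norm\eta_- .
\end{equation}
Let $\Pi'$ be the orthogonal projection of $\HH$ onto $\{0\}\times V$. By \eqref{dI}, \eqref{weq}, \eqref{high} and \eqref{Deltabound},
\begin{equation}\label{dI2}
\frac{\mathrm d}{\mathrm d\tau}\II_\delta(Z_\tau)=-\frac\gamma{2\delta^2}\E|\Pi'\Delta|^2-\frac1{2\delta^2}\E\,\QQ_Q(\Delta,\Delta)+O(K^{-\frac1{20}}).
\end{equation}
For fixed $K$, the right side is bounded uniformly in $\delta$ and $\tau$. Put $\bar g=\E[g\mid Y]$.

\smallskip\noindent\emph{Step 1: the friction term.} By \eqref{Delta}, $\Pi'\Delta=\delta\Pi'(g'-g)$. Conditional independence gives
\[
\E|\Pi'(g'-g)|^2=2r-2\E|\Pi'\bar g|^2\le2r .
\]
So the first term on the right of \eqref{dI2} is at least $-\gamma r$.

\smallskip\noindent\emph{Step 2: $\bar g$ is small.} Choose an orthonormal basis of $\HH$ made of Fourier modes, and let $\be$ be one of its elements. Let $\varphi_\delta(Y)$ be the sign of $\dual{\bar g}\be_\HH$. Regard $Z_\tau$ in \eqref{Z} as a $C^1$ function of the initial datum $x\in X$, and put
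\[
h_\delta(x)=\delta\,\E_G\,\varphi_\delta(Z_\tau(x)+\delta G).
\]
Then $|h_\delta|\le\delta$. By the Cameron--Martin formula, $h_\delta\in C^1(X)$ and
\[
\nabla h_\delta(x)[\xi]=\E_G\big[\varphi_\delta(Z_\tau(x)+\delta G)\,\dual G{DZ_\tau(x)\xi}_{\HH^3}\big].
\]
Together with \eqref{Jbound}, this shows that $h_\delta$ is a null sequence.

Take $\xi(x)=J_\tau(x)^{-1}\be$. On the set of data of size at most $R$, the linearised form of \eqref{duh} gives
\[
\big|P_K^\perp\big(J_{t_i}\xi-S(t_i-\tau)\be\big)\big|\les K^{a+\kappa-\sigma}\le K^{-\frac25},\qquad i=0,1 .
\]
Hence $\dual G{DZ_\tau\xi}_{\HH^3}$ equals $\dual g\be_\HH$ plus an error which, for fixed $x$, is a centred Gaussian variable of standard deviation $O(K^{-2/5})$. Therefore
\[
\E|\dual{\bar g}\be_\HH|=\E\big[\varphi_\delta(Y)\dual g\be_\HH\big]=\int\nabla h_\delta[\xi]\dd m+O(K^{-\frac25}).
\]
The integral tends to $0$ by Proposition \ref{closable}. The fourth moment of $\dual{\bar g}\be_\HH$ is at most $3$, so interpolation gives $\limsup_\delta\E\dual{\bar g}\be_\HH^2\les K^{-4/15}$, uniformly in $\be$. Since $\sum_\be\norm\be_-^2<\infty$, we obtain
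\begin{equation}\label{gbar}
\limsup_{\delta\to0}\E\norm{\bar g}_-^2\les K^{-\frac4{15}} .
\end{equation}

\smallskip\noindent\emph{Step 3: the nonlinear term.} In \eqref{Delta} we have $\norm{(P_K^\perp)^2\mathbf r}_-\les K^{-1}\norm\Delta_-$. By \eqref{Qbound} and \eqref{Deltabound},
\[
\delta^{-2}\,\E\,\QQ_Q(\Delta,\Delta)=\E\,\QQ_Q(g'-g,g'-g)+O(K^{2\eps-1}).
\]
As $\delta\to0$, $u-u'$ tends to $0$ in $H^{-\kappa}$ in probability, and it is bounded in $C^\alpha$. So $Q-3u^2$ and $Q-3u'^2$ tend to $0$ in $C^{1/5}$, in every moment. By the symmetry between the two replicas,
\[
\E\,\QQ_Q(g'-g,g'-g)=2\,\E\,\QQ_{3u^2}(g,g)-2\,\E\,\QQ_{3u^2}(g,g')+o(1).
\]
The first expectation on the right vanishes. Indeed, the form pairs the first component of $g$ with the second, and these two components and $u$ are mutually independent. The second expectation equals $\E\,\QQ_{3u^2}(g,\bar g)$, because $(u,g)$ and $g'$ are conditionally independent given $Y$. By \eqref{Qbound} and \eqref{gbar}, its absolute value has upper limit $O(K^{2\eps-2/15})$.

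\smallskip
We have shown that $\liminf_\delta\frac{\mathrm d}{\mathrm d\tau}\II_\delta(Z_\tau)\ge-\gamma r-CK^{-1/20}$. We integrate in $\tau$, apply Fatou's lemma and let $K\to\infty$. This gives \eqref{goal}.
\end{proof}

\begin{Corollary}\label{equilibrium}
Under $\nu$, the variable $\Pi v$ is a standard Gaussian in $V$, independent of the other Fourier coefficients. Moreover, $\nu$ is invariant under the Hamiltonian flow $\Psi_t$.
\end{Corollary}

\begin{proof}
Apply \eqref{ibp} to cutoffs of $f=\Pi v$. This gives $\int\dual\sco{\Pi v}\dd\nu=r$. By Proposition \ref{sharp}, Corollary \ref{score}(ii) and \eqref{balance},
\[
\int\norm{\sco-\Pi v}^2\dd\nu\le r-2r+r=0 .
\]
So the conditional laws in the proof of Corollary \ref{score} satisfy $\nabla\varpi=-(\Pi v)\varpi$. This proves the first claim.

It follows that the Ornstein--Uhlenbeck part of the generator integrates to zero against $\nu$. By stationarity, $\int Df[b]\dd\nu=0$ for all cylindrical $f$, where $b(\bu)=\A\bu-(0,u^3)$.

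We now use the superposition principle \cite[Theorem 7.1]{AT}. In the stationary case it says the following. Suppose that a probability measure $\nu$ on $\R^{\mathbb N}$ satisfies this identity for a Borel vector field $b$ whose coordinates are in $L^1(\nu)$. Then on any bounded time interval there is a random path which has law $\nu$ at every time and solves $\dot\bu=b(\bu)$ coordinatewise.

By Lemma \ref{moments} the hypothesis holds, and $u^3\in L^1_tL^2_x$ along almost every such path. By Duhamel's formula the path is continuous in $X$. So it equals $\Psi_t(\bu_0)$.
\end{proof}

\subsection{Identification of the measure}

\begin{Proposition}\label{identify}
We have $\nu=\rho$.
\end{Proposition}

\begin{proof}
For a pair $\bh$ of trigonometric polynomials, let $\Theta_\bh(\bu)=H(\bu+\bh)-H(\bu)$, defined by expanding and cancelling the infinite terms. This is a continuous polynomial on $X$. Call $\bh$ \emph{admissible} if
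\begin{equation}\label{adm}
\int f(\bu+\lambda\bh)e^{-\Theta_{\lambda\bh}(\bu)}\dd\nu=\int f\dd\nu
\end{equation}
for all $\lambda\in\R$ and all Borel $f\ge0$. Admissible pairs form a linear space. By Corollary \ref{equilibrium}, this space contains $\{0\}\times V$.

It is enough to check \eqref{adm} with $\le$ in place of $=$, for all $\lambda$ and all bounded continuous $f\ge0$. Indeed, the inequality then extends to Borel $f\ge0$. Applying it with $-\lambda$ to the function $f(\cdot+\lambda\bh)e^{-\Theta_{\lambda\bh}}$ gives the reverse inequality.

Let $\ba$ be admissible, and put $\bw_t=\Psi_t(\bu+\ba)-\ba$, with components $(w_t,\dot w_t)$. Since $\Psi_\tau$ preserves $\nu$,
\begin{equation}\label{conj}
\int f(\bw_\tau)\,e^{-(\Theta_\ba(\bu)-\Theta_\ba(\bw_\tau))}\dd\nu(\bu)=\int f\dd\nu .
\end{equation}
We claim that in both cases of Lemma \ref{fast}, with $\gamma=0$,
\begin{equation}\label{cocycle}
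\Theta_\ba(\bu)-\Theta_\ba(\bw_\tau)\longrightarrow\Theta_\bh(\bu)\qquad\text{for every }\bu\in X .
\end{equation}

In case (a), $\Theta_\ba(\bu)=\lambda\dual ve+\text{const}$. So the left side of \eqref{cocycle} is
\[
\lambda\int_0^\tau\dual{\Lambda^2w_t+w_t^3}e\dd t\longrightarrow\int_0^1\dual{\Lambda^2(u+\theta e)+(u+\theta e)^3}e\dd\theta=\Theta_{(e,0)}(\bu).
\]

In case (b),
\[
\Theta_\ba(\bu)=\lambda\dual u{\Lambda^2e}+\lambda\dual{u^3}e+\tfrac32\lambda^2\dual{u^2}{e^2}+\lambda^3\dual u{e^3}+\text{const}.
\]
The term of order $\lambda^3$ contributes
\[
-\lambda^3\int_0^\tau\dual{\dot w_t}{e^3}\dd t\longrightarrow-\int_0^1\dual{v-\theta e^3}{e^3}\dd\theta=\Theta_{(0,-e^3)}(\bu).
\]
For the other terms, choose $\beta$ with $\frac\sigma3<\beta<\min(\alpha,\frac\sigma2)$. The difference $w_\tau-u$ is $O(1)$ in $H^\beta$ and $O(\tau)$ in $H^{\beta-\sigma}$. So it is $O(\tau^{2\beta/\sigma})=o(\lambda^{-2})$ in $H^{-\beta}$. Since $u$ and $w_\tau$ are bounded in the algebra $C^\alpha\subset H^\beta$, we get $\dual{w_\tau^j-u^j}\phi=o(\lambda^{-2})$ for $j\le3$ and smooth $\phi$. This proves \eqref{cocycle}.

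We now apply Fatou's lemma in \eqref{conj}, for all real multiples of $e$. We find that admissibility of $(0,e)$ implies that of $(e,0)$, which in turn implies that of $(0,e^3)$. As in Lemma \ref{control}, every pair of trigonometric polynomials is admissible.

Let $\pi_M$ be the orthogonal projection onto the frequencies $|n|\le M$, and let $\mathbf y=(1-\pi_M)\bu$, with first component $y$. By \eqref{adm}, the measure $e^{\Theta_{\pi_M\bu}(\mathbf y)}\nu(\mathrm d\bu)$ is invariant under translations in the range of $\pi_M$. So the conditional law of $\pi_M\bu$ given $\mathbf y$ has density proportional to $\exp(-\frac14\int(\pi_Mu+y)^4)$ with respect to $(\pi_M)_\sharp\mu$. For cylindrical $f$ and large $M$, this gives
\[
\int f\dd\nu=\int\frac{\int f(\bw)\exp\big(-\frac14\int(\pi_Mw+y)^4\big)\dd\mu(\bw)}{\int\exp\big(-\frac14\int(\pi_Mw+y)^4\big)\dd\mu(\bw)}\dd\nu(\bu).
\]
As $M\to\infty$, we have $y\to0$ and $\pi_Mw\to w$ in $H^{d/4}\subset L^4$, because $\alpha>\frac d4$. By dominated convergence, $\int f\dd\nu=\int f\dd\rho$.
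\end{proof}

\subsection{Proofs of the main results}\label{sec:end}

We use a standard property of Feller processes on Polish spaces. Almost surely, every weak limit point as $T\to\infty$ of the empirical measures
\[
\nu_T=\frac1T\int_0^T\delta_{\bu_t}\dd t
\]
is invariant. It follows from the law of large numbers for bounded martingale differences, applied to a countable family of test functions.

\begin{proof}[Proof of Theorem \ref{thm1}]
Invariance is Proposition \ref{invariance}. Uniqueness is Proposition \ref{identify} under condition (A). An invariant probability measure with bounded density with respect to $\rho$ satisfies (A), so it equals $\rho$. Hence $\rho$ is ergodic.

For \eqref{birkhoff}, choose $\alpha'\in(\frac s4-\frac16,\alpha)$. On the stated event, the measures $\nu_T$, $T\ge1$, are tight in $X^{\alpha'}$. Their limit points are invariant and satisfy (A) in $X^{\alpha'}$. So every limit point equals $\rho$.
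\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix any $\alpha$ as in Theorem \ref{thm1}. An invariant measure satisfying (B) would equal $\rho$, by Proposition \ref{identify}. This is impossible, since $\rho(\EE)=0$.

Let $\bu_0\in\EE$, and suppose that $\liminf_{T\to\infty}\int H\dd\nu_T<\infty$ with positive probability. The sublevel sets of $H$ are compact in $X$. So on this event a subsequence of $\nu_T$ converges weakly. Almost surely the limit is invariant, and it satisfies (B) by lower semicontinuity. This is a contradiction.
\end{proof}

\begin{Remark}
The restriction $s\ge2d$ matters most in Lemma \ref{diff}. In the energy norm, the linearised nonlinearity is an operator of order $-\frac s2$, which is of trace class when $s>2d$. At $s=2d$ this just fails, and the integration by parts in time in \eqref{DM} recovers the loss. A larger gain would be needed for the beam equation on $\T^3$.
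\end{Remark}

\end{document}
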